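# Projections of Ahlfors regular sets: sharp discretised bounds and a counterexample for Hausdorff dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative form of Orponen's discretised projection theorem for regular planar sets in which all constants may grow as $\delta\to0$. For one-dimensional sets our exponent is optimal at every iterated-logarithmic growth rate. This answers a question of Orponen and Ren. We also give a negative answer to Orponen's question on Hausdorff dimension: an Ahlfors 1-regular set can have a one-dimensional set of exceptional directions. Outside a zero-dimensional set of directions, the projections of an Ahlfors 1-regular set have dimension at least $3/4$, and this value is optimal.

## 1. Results

Write $\pi_\theta(x,y)=x+\theta y$. Scales $\delta$ are dyadic, and $|A|_\delta$ is the number of dyadic $\delta$-cubes meeting $A$. Put
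$$\ell_0(\delta)=1/\delta,\qquad \ell_{j+1}(\delta)=\log_2\ell_j(\delta),\qquad \ell_j=\ell_j(\delta).$$

A measure $\mu$ is *Ahlfors $(s,C)$-regular* if $C^{-1}r^s\le\mu(B(z,r))\le Cr^s$ for $z\in\operatorname{spt}\mu$ and $0<r\le\operatorname{diam}\operatorname{spt}\mu$. Its support is then an Ahlfors $s$-regular set. More generally, $K\subset[0,1)^2$ is *upper $(s,C)$-regular* if $|K\cap Q|_r\le C(r'/r)^s$ for all dyadic squares $Q$ of side $r'\le1$ and all dyadic $r\le r'$.

A probability measure $\nu$ on $[0,1)$ is *$(\tau,C)$-Frostman* if $\nu(I)\le C|I|^\tau$ for all dyadic intervals $I$. For a set $K$ of dimension $s\le1$, let
$$E(K)=\{\theta:\dim_H\pi_\theta K<s\}.$$

### Previous results

For general sets of dimension $s\le1$ and a $\tau$-dimensional set of directions, the sharp projection exponent is $\min\{s,(s+\tau)/2\}$. This is due to Ren and Wang [RW], building on Orponen and Shmerkin [OS1]. It includes Kaufman's bound $\dim_HE(K)\le s$, and the bound $\dim_H\pi_\theta K\ge s/2$ outside a zero-dimensional set. Orponen [O1] obtained more for products of regular sets, and asked whether $\dim_HE(K)=0$ for every Ahlfors regular $K$ [O1, Question 1]. To my knowledge, the general bounds were the best ones known for this class.

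In [O2], Orponen treated regular $\mu$ and Frostman $\nu$ with *fixed* constants. His Theorem 1.13 gives, for $u<s$, $\varepsilon>0$ and small $\delta$, that $\nu$-most $\theta$ satisfy
$$|\pi_\theta F|_\delta\ge\delta^{-u}\quad\text{whenever }\mu(F)\ge\varepsilon .$$
His Theorem 1.3 asserts this for some $\theta\in\operatorname{spt}\nu$ and all $F$ with $\mu(F)\ge\delta^\kappa$. We return to that assertion below.

Orponen and Ren [OR] showed that the constants cannot grow like large powers of $\log(1/\delta)$. They asked for the sharp growth rate, noting that $\log\log(1/\delta)$ remained plausible.

Wu [W] proved that the exceptional set for *packing* dimension is countable. The papers [OS2, CSWZ] prove Marstrand's theorem for *uniformly perfect* direction measures. Neither result bounds $\dim_HE(K)$.

### New results

Fix $s,\tau\in(0,1]$. Define a continuous map $\Phi:[0,s]\to[0,s]$ by $\Phi(s)=s$ and
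$$\Phi(d)=\min\Big\{s,\ d+(1+\tau)\frac{(s-d)(1-d)}{(s-d)+(1-d)}\Big\}.$$
Let $d_0=\min\{s,(s+\tau)/2\}$ and $d_j=\Phi(d_{j-1})$. Also let $d_j^*=\Phi^{j+1}(0)$, the $(j+1)$-fold iterate. Then
$$s-d_j\le\Big(\frac{1-\tau}{2}\Big)^{j+1},\qquad\text{with equality if }s=1.$$
We have $\Phi(d)=s$ exactly when $s-d\le\tau(1-d)$. So if $s<1$, then $d_j=s$ for all large $j$.

**Theorem 1.** *Let $j\ge1$ and $0<u<d_j$. There are $\kappa,\delta_0>0$, depending only on $s,\tau,j,u$, such that the following holds for $\delta\le\delta_0$.*

*Let $\nu$ be $(\tau,\ell_j^\kappa)$-Frostman and let $K$ be upper $(s+\kappa,\ell_j^\kappa)$-regular. Let $\mu$ be a probability measure on $K$ giving mass at most $\delta^{s-\kappa}$ to each dyadic $\delta$-square. Then, for all $\theta$ outside a set of $\nu$-measure at most $\ell_j^{-\kappa}$,*
$$|\pi_\theta F|_\delta\ge\delta^{-u}\quad\text{for every Borel set }F\text{ with }\mu(F)\ge\ell_j^{-\kappa}.$$
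*If $K$ is upper $(s+\kappa,\ell_{j+1}^\kappa)$-regular, the same holds with $d_j^*$ in place of $d_j$.*

Since $d_j\to s$, every $u<s$ is covered. The next theorem shows that for $s=1$ the exponent $d_j$ is optimal, even if only one of the three constants grows.

**Theorem 2.** *Let $s\in(0,1]$, $\tau\in(0,1)$, $j\ge0$ and $u>1-(\frac{1-\tau}2)^{j+1}$. There are constants $A,C_0$ such that the following holds for all small $\delta$ and each of the three choices*
$$(C_\nu,C_\mu,C_F)=(\ell_{j+1}^A,C_0,1),\qquad(1,\ell_{j+1}^A,1),\qquad(1,C_0,\ell_{j+1}^A).$$
*There exist a $(\tau,C_\nu)$-Frostman measure $\nu$ and an Ahlfors $(s,C_\mu)$-regular probability measure $\mu$ on $[0,\frac12]^2$ such that for every $\theta\in\operatorname{spt}\nu$ some compact set $F$ satisfies*
$$\mu(F)\ge1/C_F\quad\text{and}\quad|\pi_\theta F|_\delta\le\delta^{-u}.$$

This answers the question of Orponen and Ren. For $s=1$ and $\tau<1$, constants of size $C(\delta)$ allow every exponent $u<1$ **if and only if $C(\delta)=O(\ell_j(\delta))$ for every $j$**.

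**A correction to [O2].** The third choice with $j=0$ shows that the clause "for all $F$ with $\mu(F)\ge\delta^\kappa$" in [O2, Theorem 1.3] is false when $s>(1+\tau)/2$. The gap is in the proof of [O2, Lemma 7.1], where one cube $Q$ is selected by averaging against weights $\mu_\theta(Q)$ that depend on $\theta$. Theorem 1.13 of [O2] is unaffected.

Theorem 1 replaces that clause by a range of subsets that is optimal for $s=1$. It also covers any subset of measure $\delta^{\kappa/2}$ chosen *before* $\theta$: apply it to the normalised restriction of the regular measure.

**Theorem 3.** *Let $s\in(0,1]$.*

*(a) Let $K\subset\mathbb R^2$ be a Borel set whose Hausdorff and Assouad dimensions both equal $s$, for example an Ahlfors $s$-regular set. For every $\tau\in(0,1]$,*
$$\dim_H\{\theta:\dim_H\pi_\theta K<\Phi(\Phi(0))\}\le\tau .$$
*In particular $\dim_HE(K)\le s^2$, and outside a zero-dimensional set of $\theta$,*
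$$\dim_H\pi_\theta K\ge s-\frac{s^4}{1+s+s^2+s^3}.$$

*(b) There is a compact Ahlfors $s$-regular set $K$ such that, for all $\tau\in(0,1)$ and $u>1-\frac{(1-\tau)^2}{4+2\tau}$,*
$$\dim_H\{\theta:\underline{\dim}_B\,\pi_\theta K\le u\}\ge\tau .$$

Thus [O1, Question 1] has a negative answer for every $s\in(3/4,1]$. For $s=1$ the example has $\dim_HE(K)=1$. Also for $s=1$, the threshold in (a) is $1-(1-\tau)^2/4$, so the two parts meet at $3/4$ as $\tau\to0$.

We do not claim optimality for $s<1$. In particular, Question 1 remains open for $s\le3/4$.

### Method

Suppose the fibres of $\pi_\theta$ branch at scale $R^{-a}$ and $\nu$ branches at scale $R^{-k}$. We show that the projection then typically has full branching near scale $R^{-a-k}$. Mann's theorem on sumsets counts these scales. An induction controls the remaining scales, at the cost of one exponential per step.

Comparing two nearby directions is an idea used in [O1, O2, W]. The principle that almost-invariance forces full branching underlies Hochman's inverse theorem [H]. Our way of producing invariance resembles the high entropy method of Einsiedler and Katok [EK], and the induction uses a form of local entropy averages [HS]. The examples nest several copies of the Orponen–Ren construction.

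## 2. Pointwise information

In Sections 2–4, $\mu$ and $\nu$ are arbitrary probability measures on $[0,1)^2$ and $[0,1)$. Let $R$ be a large power of two and let $N\ge R^{13}$ be an integer.

Take independent $(X,Y)\sim\mu$, $\theta\sim\nu$ and $U$ uniform on $[0,1)$, and put
$$Z=X+\theta Y+U.$$
For a real variable $V$ write $V_a=R^{-a}\lfloor R^aV\rfloor$. Identify $Q_a=(X_a,Y_a)$ with the $R^{-a}$-square containing $(X,Y)$.

For discrete variables $V,W$, let $i(V\mid W)=-\log_Rp$, where $p$ is the conditional probability, given $(\theta,U,W)$, of the value that $V$ actually takes. Write $i(V)$ when $W$ is constant. These random variables are nonnegative and satisfy the chain rule. Summing over the values of $V$ gives
$$\mathbb E R^{\,i(V\mid W)}\le M\quad\text{if $V$ has at most $M$ possible values given }(\theta,U,W),\tag{1}$$
$$\mathbb E R^{\,i(V\mid W,W')-i(V\mid W)}\le1.\tag{2}$$

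Write $\xi\preceq\xi'$ if $\mathbb ER^{c(\xi-\xi')}\le1/c$ for an absolute constant $c\in(0,1]$. By Hölder's inequality, boundedly many such relations can be added or chained.

Call an event *negligible* if its probability is $O(R^{-c})$ for some $c>0$. Here the constants may depend on fixed parameters, but not on $R,N,\mu,\nu$.

Suppose $\xi_a\preceq\xi_a'$ uniformly over at most $N$ indices $a$. Convexity gives $\mathbb ER^{(c/N)\sum(\xi_a-\xi'_a)_+}\le1+1/c$. Hence, for fixed $\varepsilon>0$,
$$\sum_a(\xi_a-\xi_a')_+\le\varepsilon N\quad\text{outside a negligible event.}\tag{3}$$

Define
$$f_a=i(Y_{a+1}\mid Y_a,Z_N),\qquad g_{a,b}=i(Z_{b+1}\mid Y_a,Z_b),$$
$$m_a=i(Q_{a+1}\mid Q_a),\qquad e_a=i(Z_{a+1}\mid Q_a),\qquad h_k=-\log_R\frac{\nu(I_{k+1})}{\nu(I_k)},$$
where $I_k$ is the $R$-adic interval of length $R^{-k}$ containing $\theta$. In order, these measure the branching of the fibres, of the projection of a horizontal strip, of $\mu$, of the projection of a square, and of $\nu$.

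For $0\le a\le b<N$ we have
$$h_k\preceq1,\qquad f_a\preceq1,\qquad e_b\preceq g_{a,b},\qquad f_a\preceq m_a-e_a.\tag{4}$$
The first two hold because each interval has $R$ children. For the others, note that $Z_b$ has at most three values given $(\theta,U,Q_b)$, and $X_a$ has at most three values given $(\theta,U,Y_a,Z_a)$. So (1) and (2) give
$$e_b=i(Z_b\mid Q_b)+i(Z_{b+1}\mid Q_b,Z_b)\preceq g_{a,b}$$
and
$$\begin{aligned}f_a&\le i(X_a\mid Y_a,Z_N)+i(Q_{a+1}\mid Q_a,Z_N)\\&\preceq i(Q_{a+1}\mid Q_a,Z_{a+1})=m_a+i(Z_{a+1}\mid Q_{a+1})-e_a\preceq m_a-e_a.\end{aligned}$$

## 3. Branching scales add

**Lemma 4.** *Let $0<\varepsilon<1$, $r\in\{1,2,3\}$ and $0\le a<N$. Then*
$$\sum_{24\le k\le N+2-a}\mathbb P\big(f_a>2\varepsilon,\ h_k>\varepsilon,\ g_{a,a+k-r}<1-\varepsilon\big)=O(NR^{-\varepsilon}).$$

*Proof.* Let $H$ and $I$ denote Shannon entropy and mutual information. Put $L=24$ and $W=Y_{a+L}-Y_a$. For a given $k$ put $v=a+k$, $b=v-r$, and
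$$J_k=I(W;Z_{v+L}\mid\theta,U,Y_a,Z_{v-L}),\qquad\gamma_k=\sqrt{J_k}+R^{-6}.$$

The entropy $H(W\mid\theta,U,Y_a,Z_l)$ is nonincreasing in $l$ and lies in $[0,L\log R]$. Its decrement from $l=v-L$ to $l=v+L$ is $J_k$. Hence $\sum_kJ_k=O(\log R)$. By Cauchy–Schwarz and $N\ge R^{13}$,
$$\sum_kR^5\gamma_k=O(N/R).$$
It therefore suffices to bound the $k$-th probability by $O(R^{-\varepsilon}+R^5\gamma_k)$.

*Step 1: a second direction.* Let $\theta'$ be a conditionally independent copy of $\theta$ given $I_k$, with $(\theta,\theta')$ independent of $(X,Y,U)$. Put
$$\eta=\theta'-\theta,\qquad Z'=Z+\eta(Y-Y_a).$$
Let $\mathcal F=\sigma(\theta,\theta',U,Y_a)$ and $\mathcal G=\sigma(\mathcal F,Z_{v-L})$. Then $I(W;Z_{v+L}\mid\mathcal G)=J_k$.

Let $U'=U-\eta Y_a \bmod 1$. The tuple $(X,Y,\theta',\theta,U')$ has the same law as $(X,Y,\theta,\theta',U)$. Also $\mathcal F=\sigma(\theta,\theta',U',Y_a)$, and $Z'$ differs from $X+\theta'Y+U'$ by an $\mathcal F$-measurable integer. Hence
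$$I(W;Z'_{v+L}\mid\mathcal F,Z'_{v-L})=J_k.$$

The difference $Z'-Z$ does not depend on $U$ and has size less than $R^{-v}$. So $\Delta=Z'_{v-L}-Z_{v-L}$ takes at most three values and is nonzero with probability at most $R^{-L}$. Thus $H(\Delta)=O(R^{-12})$.

Adding $\Delta$ to the conditioning changes a mutual information by at most $H(\Delta)$. After adding it, the conditionings $(\mathcal F,Z'_{v-L})$ and $\mathcal G$ coincide. Therefore
$$I(W;Z_{v+L}\mid\mathcal G)=O(\gamma_k^2),\qquad I(W;Z'_{v+L}\mid\mathcal G)=O(\gamma_k^2).\tag{5}$$

*Step 2: almost-invariance.* Let $W^*$ have the same conditional law as $W$ given $\mathcal G$, and be conditionally independent of $(X,Y)$. A *test function* is a $\mathcal G$-measurable random function $\psi(w,w^*,z)$ that is bounded by $1$ in absolute value and $R^v$-Lipschitz in $z$.

By (5) and Pinsker's inequality, the conditional law of $(W,W^*,Z_{v+L})$ given $\mathcal G$ is, on average, within total variation $O(\gamma_k)$ of the product of its marginals. That product is symmetric in the first two coordinates. The same holds with $Z'_{v+L}$ in place of $Z_{v+L}$. Moreover,
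$$|Z-Z_{v+L}|\le R^{-v-L},\qquad|Z+\eta W-Z'_{v+L}|\le2R^{-v-L}.$$
So every test function satisfies
$$\begin{aligned}\mathbb E\psi(W,W^*,Z)&=\mathbb E\psi(W^*,W,Z)+O(\gamma_k),\\ \mathbb E\psi(W,W^*,Z+\eta W)&=\mathbb E\psi(W^*,W,Z+\eta W)+O(\gamma_k).\end{aligned}$$
Apply the second identity to the test function $\psi(w,w^*,z-\eta w^*)$, and then use the first. With $t=\eta(W-W^*)$, we obtain
$$\mathbb E\psi(W,W^*,Z+t)=\mathbb E\psi(W,W^*,Z)+O(\gamma_k).\tag{6}$$

*Step 3: full branching.* Consider the law of $Z$ given $(\theta,U,Y_a)$. Call an $R$-adic interval of length $R^{-b-1}$ *heavy* if its mass exceeds $R^{\varepsilon-1}$ times the mass of its parent. Each parent has at most $R^{1-\varepsilon}$ heavy children. We have $g_{a,b}<1-\varepsilon$ exactly when $Z$ lies in the union $\mathcal H$ of the heavy intervals. Set
$$\varphi(z)=\big(1-R^{b+1}\operatorname{dist}(z,\mathcal H)\big)_+,\qquad G=\{|t|\ge R^{-v-2}\}.$$

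On $G$ we have $|t|\le R^{-b-1}$ and $R^5|t|\ge R^{-b}$. For any $z$, the progression $z+lt$, $0\le l<R^5$, therefore meets $O(R^5|t|R^{b+1-\varepsilon})$ tripled heavy intervals. Each of these contains $O(R^{-b-1}/|t|)$ terms. Hence, on $G$,
$$R^{-5}\sum_{0\le l<R^5}\varphi(z+lt)=O(R^{-\varepsilon}).$$
Each $\mathbf 1_G\,\varphi(z+lt)$, with $t=\eta(w-w^*)$, is a test function. Iterating (6) and averaging over $l$ gives
$$\mathbb P(G,\ g_{a,b}<1-\varepsilon)\le\mathbb E\mathbf 1_G\varphi(Z)=O(R^{-\varepsilon}+R^5\gamma_k).$$

*Step 4: the shift is rarely too small.* Let $V,V'$ be i.i.d. real variables, and let $p(V)$ be the mass of the interval containing $V$ in a grid of mesh $\rho$. Conditioning on $V'$ shows that
$$\mathbb P\big(p(V)<R^{-\varepsilon},\ |V-V'|<\rho\big)\le3R^{-\varepsilon}.$$
Apply this to $\theta,\theta'$ given $I_k$, and to $W,W^*$ given $\mathcal G$. With $f'=i(Y_{a+1}\mid Y_a,Z_{v-L})$, we get
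$$\mathbb P(h_k>\varepsilon,\ |\eta|<R^{-k-1})+\mathbb P(f'>\varepsilon,\ |W-W^*|<R^{-a-1})\le6R^{-\varepsilon}.$$
Since $v-L\le N$, (2) gives $\mathbb P(f_a>f'+\varepsilon)\le R^{-\varepsilon}$. Thus
$$\mathbb P(f_a>2\varepsilon,\ h_k>\varepsilon,\ G^c)\le7R^{-\varepsilon}.$$
Together with Step 3, this proves the lemma. ∎

## 4. Counting the scales

We use two published results.

**Mann's theorem [M].** For sets of nonnegative integers, let $\sigma(A)=\inf_{m\ge1}|A\cap[1,m]|/m$. If $0\in A\cap S$, then $\sigma(A+S)\ge\min\{1,\sigma(A)+\sigma(S)\}$.

**Green's removal lemma [G].** For every $\lambda>0$ there is $\varepsilon>0$ with the following property. Let $A_1,A_2,A_3$ be subsets of a finite abelian group $\Gamma$ such that $a_1+a_2=a_3$ has at most $\varepsilon|\Gamma|^2$ solutions with $a_i\in A_i$. Then all solutions can be destroyed by deleting at most $\lambda|\Gamma|$ elements from each set.

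**Lemma 5.** *Given $\beta,\tau,\rho>0$, there is $\varepsilon_1>0$ such that the following holds for large $N$ and all integers $0\le M\le N$. Let $A,S,B\subset[0,M)\cap\mathbb Z$ satisfy*
$$|A\cap[0,m)|\ge\beta m-\varepsilon_1N,\qquad|S\cap[0,m)|\ge\tau m-\varepsilon_1N\qquad(0\le m\le M).$$
*Suppose that at most $\varepsilon_1N^2$ pairs in $A\times S$ have their sum in $B+\{1,2,3\}$. Then*
$$|B|\le(1-\beta-\tau)_+M+\rho N.$$

*Proof.* We may assume $\rho<\min\{\beta,\tau,1\}$ and $M>\rho N$. Let $\lambda=\rho/10$ and take $\varepsilon_1\le\lambda^2/2$ small. Apply the removal lemma in $\mathbb Z/3N\mathbb Z$. After deleting at most $\lambda^2N/2$ elements from each of $A$, $S$ and $B+\{1,2,3\}$, we obtain sets $A',S',B'$ with $(A'+S')\cap B'=\emptyset$.

Let $a_1$ minimise $|A'\cap[0,m)|-(\beta-\lambda)m$ over integers $m\in[0,M]$. This function vanishes at $0$ and is at least $\lambda m-\lambda^2N$, so $a_1\le\lambda N$. With $M'=M-\lceil\lambda N\rceil$, minimality gives
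$$|A'\cap[a_1,a_1+m)|\ge(\beta-\lambda)m\qquad(1\le m\le M').$$
In particular $a_1\in A'$, and the set
$$\tilde A=\{0\}\cup\{m\ge1:\ a_1+m-1\in A'\text{ or }m>M'\}$$
has $\sigma(\tilde A)\ge\beta-\lambda$. Define $k_1$ and $\tilde S$ from $S'$ in the same way.

By Mann's theorem, $\tilde A+\tilde S$ omits at most $((1-\beta-\tau)_++2\lambda)M'$ integers $m\in[1,M']$. If such an $m$ is not omitted, then $b=a_1+k_1+m-3$ satisfies $b+r\in A'+S'$ for some $r\in\{1,2,3\}$. If also $b\in B$, then $b+r$ was deleted. This happens for at most $2\lambda^2N$ values of $b$.

Finally, as $m$ runs over $[1,M']$, the numbers $b$ cover all but $3\lambda N+3$ integers of $[0,M)$. Adding these three contributions proves the lemma. ∎

**Proposition 6.** *Fix $s,\tau,\beta,q>0$ and $d\in[0,1]$, and let*
$$u<\min\{s-q\beta,\ 1-(1-d)(1-\beta-\tau)_+\}.\tag{7}$$
*There is $\varepsilon>0$ such that, outside a negligible event, the following two conditions together imply $i(Z_N)\ge uN$.*

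*(a) For all $a\le N$, we have $i(Q_a)\ge sa-\varepsilon N$ and $\sum_{k<a}h_k\ge\tau a-\varepsilon N$.*

*(b) We have $\sum_{a<N}(f_a-q)_+\le\varepsilon N$ and $\sum_{b<N}(d-e_b)_+\le\varepsilon N$.*

*Proof.* Choose $\rho>0$ so that $u+2\rho$ still satisfies (7). Take $\varepsilon_1$ from Lemma 5, and take $\varepsilon$ small in terms of $\varepsilon_1,\rho,q,\beta$. Fix a set $\mathcal A\subset\{0,\dots,N\}$ of $O(1/\varepsilon)$ points that contains $0$ and $N$ and has gaps at most $\varepsilon N$.

Outside a negligible event, the following hold for all $a_0\in\mathcal A$.

1. We have $\sum_{k<N}(h_k-1)_+\le\varepsilon N$ and $\sum_{a_0\le b<N}(e_b-g_{a_0,b})_+\le\varepsilon N$.
2. We have $i(Y_{a_0},Z_{a_0})\ge i(Q_{a_0})-1$.
3. At most $\varepsilon N^2$ pairs $(a,k)\in[a_0,N)\times[0,N)$ satisfy $f_a>2\varepsilon$, $h_k>\varepsilon$, and $g_{a_0,b}<1-2\varepsilon$ for some $b\in[a_0,N)$ with $a+k-b\in\{1,2,3\}$.

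Property 1 follows from (3) and (4). Property 2 follows from (1) applied to $i(X_{a_0}\mid Y_{a_0},Z_{a_0})$. For property 3, (2) gives $\mathbb P(g_{a,b}>g_{a_0,b}+\varepsilon)\le R^{-\varepsilon}$ when $a\ge a_0$. There are at most $24N$ pairs with $k<24$. By Lemma 4, the expected number of pairs is therefore $O(N^2R^{-\varepsilon})$, and Markov's inequality applies.

Fix an outcome satisfying 1–3, (a) and (b). Choose $a_0\in\mathcal A$ minimising
$$i(Y_a,Z_N)-q\beta a=i(Z_N)+\sum_{a'<a}f_{a'}-q\beta a .$$
Put $M=N-a_0$. Comparison with $a=0$ gives
$$i(Z_N)\ge i(Y_{a_0},Z_N)-q\beta a_0.\tag{8}$$
Comparison with the last point of $\mathcal A$ not exceeding $a_0+m$ gives
$$\sum_{a_0\le a<a_0+m}f_a\ge q\beta(m-\varepsilon N)\qquad(0\le m\le M).$$

Define subsets of $[0,M)$ by
$$A=\{a:f_{a_0+a}>2\varepsilon\},\quad S=\{k:h_k>\varepsilon\},\quad B=\{b:g_{a_0,a_0+b}<1-2\varepsilon\}.$$
By (b), $q|A\cap[0,m)|\ge q\beta(m-\varepsilon N)-3\varepsilon N$. By (a) and property 1, $|S\cap[0,m)|\ge\tau m-3\varepsilon N$. With property 3, Lemma 5 yields
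$$|B|\le(1-\beta-\tau)_+M+\rho N.$$

For $b\in a_0+B$, use $g_{a_0,b}\ge d-(d-e_b)_+-(e_b-g_{a_0,b})_+$. For the other $b$, use $g_{a_0,b}\ge1-2\varepsilon$. This gives
$$i(Y_{a_0},Z_N)=i(Y_{a_0},Z_{a_0})+\sum_{a_0\le b<N}g_{a_0,b}\ge sa_0+M-(1-d)|B|-5\varepsilon N-1.$$
By (8),
$$i(Z_N)\ge(s-q\beta)a_0+\big[1-(1-d)(1-\beta-\tau)_+\big]M-\rho N-5\varepsilon N-1\ge uN.\qquad∎$$

We will use two choices of parameters.

**Choice I.** Take $q=1$ and $d=0$. Every $u<d_0$ satisfies (7), with $\beta=(s-\tau)/2$ if $s>\tau$ and with $\beta$ small otherwise. This recovers the exponent of [OS1, RW].

**Choice II.** Take $0\le d<s\le1$ and $q=s-d$. Every $u<\Phi(d)$ satisfies (7) for some $\beta>0$. To see this, let
$$\beta^*=\frac{(s-d)-\tau(1-d)}{(s-d)+(1-d)}.$$
If $\beta^*>0$, both terms in (7) equal $\Phi(d)$ at $\beta=\beta^*$. Otherwise their minimum tends to $s$ as $\beta\to0$.

## 5. Proofs of Theorems 1 and 3(a)

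For a dyadic $\delta$-square $Q$, let
$$T_\theta(Q)=\{z:\operatorname{dist}(\pi_\theta z,\pi_\theta Q)\le\delta\}.$$
Call $Q$ *$(u,\kappa)$-bad* for $(\mu,\theta)$ if
$$\mu(Q)\le\delta^{s-\kappa}\quad\text{and}\quad\mu(T_\theta(Q))\ge\delta^u.$$
Let $\mathrm{Bad}^\delta_\theta$ be the union of the bad squares.

**Proposition 7.** *Let $j\ge0$ and $0<u<d_j$. There are $\kappa,\delta_0>0$ such that, for $\delta\le\delta_0$,*
$$\int\mu(\mathrm{Bad}^\delta_\theta)\,d\nu(\theta)\le\ell_{\max\{j,1\}}^{-\kappa}$$
*whenever $\nu$ is $(\tau,\ell_j^\kappa)$-Frostman and $\mu$ is any probability measure on an upper $(s+\kappa,\ell_j^\kappa)$-regular set.*

*Starred version: the same holds for $0<u<d_j^*$ if the set is upper $(s+\kappa,\ell_{j+1}^\kappa)$-regular.*

*Proof.* We prove both versions by induction on $j$. Decreasing $\kappa$ strengthens the hypotheses and shrinks the bad set. So it suffices to show, for some $\kappa,c>0$, that the event $\mathcal B=\{(X,Y)\in\mathrm{Bad}^\delta_\theta\}$ has probability $O(\ell_{\max\{j,1\}}^{-c})$.

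Let $R$ be the largest power of two not exceeding $\ell_1^{1/14}$, and let $N=\lceil\ell_1/\log_2R\rceil$. For small $\delta$,
$$R\ge\ell_1^{1/15},\qquad N\ge R^{13},\qquad R^{-N}\le\delta<R^{1-N}.$$
In particular, negligible events may be discarded.

Fix $u'>u$ that is still below $d_j$ (respectively $d_j^*$). We apply Proposition 6 to $u'$ as follows.

- If $j=0$ in the unstarred version, use Choice I.
- If $j=0$ in the starred version, use Choice II with $d=0$.
- If $j\ge1$, use Choice II with $0<d<d_{j-1}$ (respectively $d^*_{j-1}$) and $u'<\Phi(d)$. Such a $d$ exists by continuity.

This fixes $\varepsilon$. We take $\kappa$ small afterwards.

*An upper bound for $i(Z_N)$.* Let $T$ be the tube $T_\theta(Q)$ of the $\delta$-square containing $(X,Y)$. Then $\pi_\theta T+U$ lies in the $6R+3$ grid intervals of length $R^{-N}$ nearest to the one containing $Z$. Summing over the values of $Z_N$ gives
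$$\mathbb E\big[\mu(T)R^{i(Z_N)}\big]\le6R+3.$$
Thus $\mu(T)\le R^{2-i(Z_N)}$ outside a negligible event. On $\mathcal B$ this gives $i(Z_N)\le uN+2<u'N$.

It remains to verify (a) and (b) on $\mathcal B$, outside an event of acceptable probability.

*Condition (a).* The Frostman bound gives $\sum_{k<a}h_k\ge\tau a-\kappa N$. On $\mathcal B$ we have
$$i(Q_N)\ge(s-2\kappa)N.\tag{9}$$
By upper regularity and (1), $i(Q_N\mid Q_a)\le s(N-a)+3\kappa N$ for all $a$, except with probability at most $NR^{-\kappa N}$. Subtracting gives $i(Q_a)\ge sa-5\kappa N$.

*Condition (b).* For Choice I this follows from (3) and (4). In all other cases the regularity constant is at most $\ell_1^\kappa\le R^{15\kappa}$, so $m_a\preceq s+16\kappa$. By (3), (9) and $\sum_{a<N}m_a=i(Q_N)$, we may assume that
$$\sum_{a<N}(m_a-s)_+\le17\kappa N,\qquad\sum_{a<N}(s-m_a)_+\le19\kappa N.\tag{10}$$
Since $q=s-d$,
$$(f_a-q)_+\le(f_a-m_a+e_a)_++(m_a-s)_++(d-e_a)_+.$$
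By (3), (4) and (10), it therefore suffices to prove
$$\sum_{b<N}(d-e_b)_+\le\varepsilon N/2.\tag{11}$$
This is trivial when $d=0$, which completes the case $j=0$.

*The inductive step.* Let $j\ge1$, and let $\kappa'$ be the constant given by the inductive hypothesis for $(j-1,d)$. Put $\gamma=\varepsilon/8$ and take $\kappa\le\gamma\kappa'/30$. For small $\delta$,
$$\Lambda:=\ell_{j-1}(1/R)\ge\ell_j(\delta)^{1/15},\qquad \ell_j(1/R)\ge\ell_{j+1}(\delta)^{1/15}.$$
In particular, $\nu$ is $(\tau,\Lambda^{\kappa'/2})$-Frostman.

For an $R$-adic square $Q$ of positive mass, let $\mu^Q$ be the normalised restriction of $\mu$ to $Q$, rescaled to $[0,1)^2$. It satisfies the regularity assumption of the inductive hypothesis at scale $1/R$. Let $E_Q$ be the set of $\theta$ for which the $(d,\kappa')$-bad $1/R$-squares of $(\mu^Q,\theta)$ have total mass greater than $\gamma$. We claim that
$$\nu(E_Q)\le\Lambda^{-\kappa'/2}.$$
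Otherwise the normalised restriction of $\nu$ to $E_Q$ would be $(\tau,\Lambda^{\kappa'})$-Frostman. The inductive hypothesis would then bound $\gamma$ by a quantity that tends to zero with $\delta$.

Since $\theta$ and $Q_b$ are independent, Markov's inequality shows that $\theta\in E_{Q_b}$ for at most $\gamma N$ indices $b<N$, except with probability $O(\Lambda^{-\kappa'/2})$.

Let $\chi_b$ be the indicator of the event that $\theta\notin E_{Q_b}$ and the rescaled square $Q_{b+1}$ is bad for $(\mu^{Q_b},\theta)$. Then $\chi_b$ is a function of $(\theta,Q_{b+1})$, and $\mathbb E[\chi_b\mid\theta,Q_b]\le\gamma$. Orthogonality of martingale differences and Chebyshev's inequality give $\sum_b\chi_b\le2\gamma N$, except with probability $O(1/N)$.

By (10), at most $\gamma N$ indices have $m_b<s-\kappa'$. So for all but $4\gamma N$ indices $b$, the rescaled square $Q_{b+1}$ has mass at most $R^{-s+\kappa'}$ and is not bad. Its tube then has $\mu^{Q_b}$-mass less than $R^{-d}$. The tube contains all the rescaled points with the same value of $Z_{b+1}$, so $e_b\ge d$. This proves (11). ∎

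**Proof of Theorem 1.** Apply Proposition 7 with some $u'>u$, and call the resulting constant $3\kappa$. Outside a set of $\theta$ of $\nu$-measure at most $\ell_j^{-\kappa}$, we have $\mu(\mathrm{Bad}^\delta_\theta)\le\ell_j^{-2\kappa}$.

Every $\delta$-square satisfies the mass condition in the definition of badness. So every $\delta$-interval meeting $\pi_\theta(F\setminus\mathrm{Bad}^\delta_\theta)$ has $\pi_\theta\mu$-mass less than $\delta^{u'}$. Hence, for small $\delta$,
$$|\pi_\theta F|_\delta\ge\tfrac12\ell_j^{-\kappa}\delta^{-u'}\ge\delta^{-u}.\qquad∎$$

**Proof of Theorem 3(a).** By applying shears, it suffices to treat $\theta\in[0,1)$. Fix $0<u<d_1^*=\Phi(\Phi(0))$, and take $\kappa<s$ from the starred Proposition 7 with $j=1$.

Frostman's lemma gives a probability measure $\mu$ on a compact subset of $K$ with $\mu(B(z,r))=O(r^{s-\kappa/2})$. After a homothety its support lies in $[0,1)^2$. By the definition of Assouad dimension, the support is upper $(s+\kappa,C)$-regular for some $C$.

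Fix $\lambda>1$, put $\delta_k=2^{-\lfloor\lambda^k\rfloor}$, and consider the Borel set
$$E=\Big\{\theta:\sum_k\mu(\mathrm{Bad}^{\delta_k}_\theta)=\infty\Big\}.$$
Since $\sum_k\ell_1(\delta_k)^{-\kappa}<\infty$, Proposition 7 gives $\nu(E)=0$ for every $\tau$-Frostman measure $\nu$, whatever its constant. By Frostman's lemma, $\dim_HE\le\tau$.

Let $\theta\notin E$. By Borel–Cantelli, $\mu$-almost every $z$ satisfies $\pi_\theta\mu(B(\pi_\theta z,\delta_k))<\delta_k^u$ for all large $k$. Hence $\dim_H\pi_\theta K\ge u/\lambda$. Letting $u\to d_1^*$ and $\lambda\to1$ along sequences proves the first assertion.

For $\tau\le s$ we have $d:=\Phi(0)=s(1+\tau)/(1+s)$. If $\tau=s^2$, then
$$s-d=\frac{s^2(1-s)}{1+s}\le\frac{s^2(1-s^3)}{1+s}=\tau(1-d),$$
so $\Phi(d)=s$. As $\tau\to0$,
$$\Phi(d)\to\frac{s}{1+s}+\frac{s^2}{(1+s)(1+s^2)}=s-\frac{s^4}{1+s+s^2+s^3}.$$
These give the two particular cases. ∎

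## 6. The examples

This section is independent of Sections 2–5. For $S\subset\mathbb N=\{1,2,\dots\}$, write $S(m)=|S\cap[1,m]|$, $S^c=\mathbb N\setminus S$, and
$$\mathcal C(S)=\Big\{\sum_{m\in S}\omega_m2^{-m}:\ \omega_m\in\{0,1\}\Big\}.$$
If $S(m)\ge\tau m-w$ for all $m\ge0$, then the fair coin-tossing measure on $\mathcal C(S)$ is $(\tau,2^w)$-Frostman. Intervals of digit positions are intervals of integers.

### Regular sets

Let $G=\{m\in\mathbb N:\lfloor sm\rfloor>\lfloor s(m-1)\rfloor\}$. Suppose each vector $v_m$ is either $(1,0)$ or of the form $(-\phi,1)$, with $\phi\in[0,1]$ depending on $m$. Put
$$K=\Big\{\sum_{m\in G}\omega_m2^{-m}v_m:\ \omega_m\in\{0,1\}\Big\}.\tag{12}$$

The $2^{\lfloor sn\rfloor}$ partial sums of order $n$ are $2^{-n}$-separated. Indeed, if two of them differ at a digit with $v_m\ne(1,0)$, compare their second coordinates. Otherwise compare their first coordinates. The tails have length at most $2^{1-n}$. So the coin-tossing measure on $K$ is Ahlfors $s$-regular, with a constant independent of the vectors $v_m$.

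### One level

The next lemma is a version of the construction in [OR].

**Lemma 8.** *Let $\beta,\gamma>0$ and $t=1-2\beta-\gamma>0$. Let $P$, $\beta P$ and $\gamma P$ be positive integers, and put $M=P2^{\gamma P}$. Define*
$$D=\bigcup_{p\ge0}\big(pP,(p+\beta)P\big],$$
$$S=\big(\beta P,(\beta+\gamma)P\big]\ \cup\bigcup_{0\le q<2^{\gamma P}}\big((q+\beta+\gamma)P,(q+1-\beta)P\big].$$
*Then $S(m)\ge t(m-\beta P)$ for $m\le M$, and*
$$\mathcal C(S)\cdot\mathcal C(D)\subset\mathcal C(D^c)+\mathcal C(D^c).$$

*Proof.* It suffices to check the counting bound at the right ends of the gaps of $S$. It is trivial at $m=\beta P$. At the other right ends, including $m=M$, we have $S(m)=(qt+\gamma)P$ and $m\le(q+\beta+\gamma)P$ for some $q\ge1$. The bound follows.

Write $y\in\mathcal C(D)$ as $\sum_py_p2^{-(p+\beta)P}$, with integers $0\le y_p<2^{\beta P}$. Write $\theta\in\mathcal C(S)$ as $\theta'+\theta''$, where
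$$\theta'=c\,2^{-(1-\beta)P},\qquad\theta''=\sum_{0\le q<2^{\gamma P}}c_q2^{-(q+1-\beta)P},$$
with integers $0\le c<2^{(1-2\beta)P}$ and $0\le c_q<2^{tP}$.

Since $\gamma+t+\beta=1-\beta$, both $\theta'y$ and $\theta''y$ have the form $\sum_{r\ge0}n_r2^{-(r+1)P}$ with integers $0\le n_r<2^{(1-\beta)P}$. Such numbers lie in $\mathcal C(D^c)$. ∎

### Several levels

Take parameters $(\beta_i,\gamma_i,P_i)$ for $0\le i\le j$, and let $t_i,M_i,D_i,S_i$ be as in Lemma 8. Assume that $t_i(1-1/P_0)\ge\tau$ for all $i$. For $i<j$, assume that
$$P_i\text{ divides both }P_{i+1}\text{ and }\beta_{i+1}P_{i+1},\qquad P_{i+1}\le2^{\gamma_iP_i}.$$
Put
$$D=\bigcap_iD_i,\qquad S=\bigcup_iS_i,\qquad w=\lceil\tau\beta_0P_0\rceil .$$

If $i\ge1$ and $M_{i-1}\le m\le M_i$, then $m\ge P_0P_i$, so $S(m)\ge t_i(m-P_i)\ge\tau m$. Using $S_0$ for $m\le M_0$, we obtain
$$S(m)\ge\tau(m-\beta_0P_0)\quad(m\le M_j),\qquad\min S>\beta_0P_0\ge w.\tag{13}$$
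In particular, the counting function of $[1,w]\cup S$ is at least $\tau m$ for $m\le M_j$.

Let $\Sigma$ be the $(2j+3)$-fold sumset of $\mathcal C(D^c)$. Each $\theta\in\mathcal C(S)$ is a sum of elements $\theta_i\in\mathcal C(S_i)$. Since $D\subset D_i$, Lemma 8 gives
$$\mathcal C(D^c)+\mathcal C(S)\cdot\mathcal C(D)\subset\Sigma.\tag{14}$$

The set $D$ has period $P_j$ and density $\beta_0\cdots\beta_j$, and it is a union of blocks of $D_0$. Thus $D^c\cap[1,n]$ consists of at most $n/P_0+2$ runs. A run of length $l$ contributes at most $(2j+3)2^l$ possible values to a sum in $\Sigma$. The digits beyond $n$ contribute $O_j(2^{-n})$. Therefore
$$\log_2|\Sigma|_{2^{-n}}\le(1-\beta_0\cdots\beta_j)\,n+O_j(n/P_0+P_j).\tag{15}$$

### Proof of Theorem 2

Choose dyadic rationals $\beta,\gamma>0$ with $1-2\beta-\gamma>\tau$ and $1-\beta^{j+1}<u$, and use them at every level. Write $\delta=2^{-n}$ and put $P_{j+1}=n$. For $i=j,\dots,0$, let $P_i$ be the least power of two with $2^{\gamma P_i}\ge P_{i+1}$.

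Then $P_i\asymp\ell_{j+2-i}$. So for small $\delta$ all the assumptions above hold, $M_j\ge n$, and
$$2^{P_0}\le\ell_{j+1}^{O(1)}.$$

Let $\bar S=S\cup(n,\infty)$. It satisfies the counting bound in (13) for all $m$. Define $K$ by (12), with $v_m=(0,1)$ for $m\in D$ and $v_m=(1,0)$ otherwise. For $\theta\in\mathcal C(\bar S)$, (14) shows that $\pi_\theta K$ lies within $\delta$ of $\Sigma$. By (15),
$$|\pi_\theta K|_\delta\le\delta^{-(1-\beta^{j+1})-o(1)}\qquad(\theta\in\mathcal C(\bar S)).\tag{16}$$

*First choice.* Use the coin-tossing measures on $K$ and $\mathcal C(\bar S)$. The latter is $(\tau,2^{P_0})$-Frostman.

*Second choice.* Replace $K$ by its image under $(x,y)\mapsto(x,2^{-\beta P_0}y)$, and replace $\bar S$ by $\bar S-\beta P_0$. The family of projected sets is unchanged. By (13) the new Frostman constant is $1$. The new regularity constant is $2^{O(P_0)}$.

*Third choice.* Let $\nu$ be the coin-tossing measure on $\mathcal C([1,w]\cup\bar S)$, which is $(\tau,1)$-Frostman. For $\phi=\sum_{m\le w}\omega_m2^{-m}$, put
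$$K_\phi=\Big(\sum_{m\le w}\omega_m2^{-m/s},\,0\Big)+\frac{2^{-w/s}}{10}\,\{(x-\phi y,y):(x,y)\in K\}.$$
Give each $K_\phi$ its coin-tossing measure, scaled to have total mass $2^{-w}$, and let $\mu$ be the sum.

The base points are $2^{-w/s}$-separated. They are the level-$w$ points of the Ahlfors $s$-regular self-similar set generated by two maps of ratio $2^{-1/s}$. This gives the regularity of $\mu$ at radii above $2^{-w/s}$, and the regularity of $K$ gives it at smaller radii. The constant depends only on $s$.

Every $\theta\in\operatorname{spt}\nu$ has the form $\phi+\theta'$ with $\theta'\in\mathcal C(\bar S)$. Take $F=K_\phi$. Then $\mu(F)=2^{-w}\ge\ell_{j+1}^{-O(1)}$. The set $\pi_\theta F$ is a translated and contracted copy of $\pi_{\theta'}K$, so (16) applies.

In each case a fixed homothety moves the example into $[0,\frac12]^2$. ∎

### Proof of Theorem 3(b)

We use two levels, and place the $2^w$ shears in successive ranges of scales.

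Consider all tuples $(\tau,\beta_0,\gamma_0,\beta_1,\gamma_1)$ of positive dyadic rationals such that
$$2\beta_i+\gamma_i<1-\tau\quad(i=0,1),\qquad\tau\beta_0<\gamma_0.\tag{17}$$
List them in a sequence in which each occurs infinitely often.

At stage $r$, use the $r$-th tuple, a large power of two $P_0\ge r$, and $P_1=2^{\gamma_0P_0}$. The construction with $j=1$ gives $D,S,w,M_1,\Sigma$. Put
$$n_k=P_1P_0^k\qquad(0\le k\le2^w).$$
Since $\tau\beta_0<\gamma_0$, we have $2^w\log_2P_0=o(P_1)$ as $P_0\to\infty$. So we can choose $P_0$ large enough that
$$n_{2^w}\le P_12^{\gamma_1P_1}=M_1,$$
and also that $w$ is at least $r$ times the value of $M_1$ at the previous stage. The ranges $(n_0,n_{2^w}]$ of different stages are then disjoint.

Enumerate $\mathcal C([1,w])=\{\phi_1,\dots,\phi_{2^w}\}$, and set
$$v_m=(-\phi_k,1)\qquad\text{for }m\in D\cap(n_{k-1},n_k].$$
Put $v_m=(1,0)$ for every $m$ not assigned at any stage. Then (12) defines a compact Ahlfors $s$-regular set $K$.

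With the data of stage $r$, let
$$S^{(r)}=[1,w]\cup S\cup(M_1,\infty).$$
By (13), $S^{(r)}(m)\ge\tau m$ for all $m$.

Let $\theta\in\mathcal C(S^{(r)})$. For some $k$, the number $\theta-\phi_k$ is within $2^{-M_1}$ of $\mathcal C(S)$. Split the digits of a point of $K$ into three ranges and consider their contributions to its projection.

- The digits up to $n_{k-1}$ contribute one of at most $2^{n_k/P_0}$ values.
- The digits in $(n_{k-1},n_k]$ contribute $x+(\theta-\phi_k)y$, with $x\in\mathcal C(D^c)$ and $y\in\mathcal C(D)$. By (14) this lies within $2^{-n_k}$ of $\Sigma$.
- The later digits contribute $O(2^{-n_k})$.

Since $P_1\le n_k/P_0$, (15) gives
$$\log_2|\pi_\theta K|_{2^{-n_k}}\le\big(1-\beta_0\beta_1+O(1/r)\big)n_k.\tag{18}$$

Now fix a tuple, and let $S^*$ be the intersection of the sets $S^{(r)}$ over the stages that use it. By (18), every $\theta\in\mathcal C(S^*)$ satisfies
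$$\underline{\dim}_B\,\pi_\theta K\le1-\beta_0\beta_1.$$

The complement of $S^{(r)}$ lies in the interval $(w,M_1]$ of stage $r$. Given a large $m$, let $r$ be the last stage using our tuple for which $w\le m$. Later stages remove nothing from $[1,m]$. Earlier stages remove at most $w/r\le m/r$ integers. Hence $S^*(m)\ge(\tau-1/r)m$, and the mass distribution principle gives
$$\dim_H\mathcal C(S^*)\ge\tau.$$

Finally, (17) allows $\beta_0$ arbitrarily close to $\frac{1-\tau}{2+\tau}$ and $\beta_1$ arbitrarily close to $\frac{1-\tau}2$. Given $\tau$ and $u$ as in the theorem, we can therefore choose a tuple whose first entry is at least $\tau$ and for which $1-\beta_0\beta_1<u$. ∎
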